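\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\Ppoly}{\mathbf{P}/\mathrm{poly}}
\newcommand{\SD}{\mathit{SD}}
\newcommand{\PATH}{\mathit{PATH}}
\newcommand{\addr}{\mathrm{addr}}

\begin{document}

\title{The Smallest Approximate Distance Oracle Is Hard to Approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dinitz and Zhang asked whether one can find a nearly smallest approximate distance oracle for a given input, and gave $O(\log n)$-approximations within two specific families of oracles. We show that once the family is not fixed the answer is no, and that for large stretch the worst-case constructions are the best possible approximation algorithms.

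First consider all oracles whose answers are certified by a set of stored distances. For every fixed stretch $t>1$, it is NP-hard to approximate the number of stored distances within $n^{1/(52t)}$. For $t\ge55$ we determine the approximability up to a constant factor: unless $\NP\subseteq\Ppoly$, the best ratio is $\Theta(\gamma_t(n)/n)$, where $\gamma_t(n)$ is the maximum size of a graph of girth greater than $t+1$. Both results also hold for the sparsest $t$-spanner of a weighted graph, where they show that the greedy algorithm is optimal for $t\geq 55$.

We then allow a path-reporting oracle to be an arbitrary program. Its size is NP-hard to approximate within $n^{1/4-\varepsilon}$ under randomized reductions. At stretch $9$, it is hard to tell graphs that have a fast oracle of $n^{1+\varepsilon}$ bits from graphs on which every oracle, however slow, needs $\Omega(n^{6/5})$ bits. The latter is the Thorup--Zwick bound up to a logarithm. None of the proofs uses the PCP theorem.
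\end{abstract}

\section{Introduction}\label{sec:intro}

An approximate distance oracle for an $n$-point metric space $(V,d)$ is a compressed form of its distance matrix. It has \emph{stretch} $t$ if its answer to every query $(u,v)$ lies between $d(u,v)$ and $t\cdot d(u,v)$. Thorup and Zwick~\cite{TZ05} achieved stretch $2k-1$ with $O(kn^{1+1/k})$ words, and when the metric comes from a graph their oracle also reports paths. Under the girth conjecture of Erd\H{o}s, some inputs require $\Omega(n^{1+1/k})$ bits.

Other inputs need far less, and one would like a preprocessing algorithm that takes advantage of this. Dinitz and Zhang~\cite{DZ17} therefore asked for the smallest oracle for a \emph{given} input. To make the question precise they fixed a construction and optimized its random choices. They obtained tight $\Theta(\log n)$ bounds for the stretch-$3$ Thorup--Zwick oracle and for the P\v{a}tra\c{s}cu--Roditty oracle~\cite{PR10}. Another restricted family, hub labelings, also has an $O(\log n)$-approximation~\cite{CHKZ03}.

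Here we return to the question behind these results, in which the algorithm must compete with oracles of any shape. We formalize it in two ways. In the first, the oracle stores any set of distances it likes and may use any query algorithm whose answers they certify. In the second, the oracle is an arbitrary program that reports paths. Both problems turn out to be hard to approximate within a polynomial factor at every fixed stretch. Moreover, for large stretch it is hard to distinguish inputs with a fast linear-size oracle from inputs that are essentially as bad as the worst case.

\paragraph{Relationship to Spanners.}
Our first problem is equivalent to finding the sparsest $t$-spanner of a metric. The greedy algorithm~\cite{ADDJS93} is an $O(n^{1/k})$-approximation for $t=2k-1$, simply because every spanner has at least $n-1$ edges. Improving on it is a long-standing problem; see~\cite{LSTTZ25} for a recent account. Berman et al.~\cite{BBMRY13} gave an $\tilde O(\sqrt n)$-approximation for every stretch, and Dinitz and Zhang~\cite{DZ16} showed that the flow LP has an integrality gap close to the greedy ratio. Elkin and Peleg~\cite{EP07} proved hardness $2^{\log^{1-\varepsilon}n}$ for several weighted and directed variants. Dinitz, Kortsarz and Raz~\cite{DKR16} proved hardness $2^{(\log^{1-\varepsilon}n)/t}$ for unweighted graphs, assuming that NP has no randomized quasi-polynomial algorithms. These proofs start from Label Cover, for which polynomial NP-hardness is open, and we know of no published polynomial NP-hardness for spanners. We avoid Label Cover by using paths with many short edges. Our instances are therefore weighted.

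\paragraph{Relationship to Program Minimization.}
Our second problem is a relative of the minimum circuit size problem. Under cryptographic assumptions such problems are easily seen to be hard, since pseudorandom inputs are compressible and random ones are not~\cite{KC00}. The difficulty is to prove hardness from a worst-case assumption about NP. Hirahara~\cite{Hir22} did this for partial functions, and we borrow his idea of planting random secrets of which a small program can know only a few.

\section{Definitions and Preliminaries}\label{sec:prelim}

The stretch $t>1$ is a fixed rational number, and hidden constants may depend on it. We write $[a]=\{0,\dots,a-1\}$. Let $\gamma_t(n)$ be the maximum number of edges in an $n$-vertex graph with no cycle of length at most $t+1$. It is standard that $\gamma_{2k-1}(n)=O(n^{1+1/k})$. The girth conjecture says that this is tight, which is known for $k=1,2,3,5$.

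\subsection{Oracles That Store Distances}

Given a set $H$ of pairs of points, give each pair its length under $d$ and let $d_H$ be the resulting shortest-path distance.

\begin{definition}
An oracle is \emph{certified by $H$} if its answer to every query $(u,v)$ is at least $d_H(u,v)$. The \emph{$\SD_t$-optimization problem} (for ``stored distances'') is to find, given $(V,d)$, a smallest set $H$ that certifies some oracle of stretch $t$.
\end{definition}

The triangle inequality gives no better upper bound than $d_H$, so this definition covers every oracle whose correctness follows from the distances it stores, including those of~\cite{TZ05,PR10,CHKZ03}. The feasible sets $H$ are exactly the $t$-spanners of $(V,d)$, that is, the sets with $d_H\le t\cdot d$. The greedy algorithm finds one with at most $\gamma_t(n)$ pairs~\cite{ADDJS93}, so its ratio is at most $\gamma_t(n)/(n-1)$.

\subsection{Unrestricted Path-Reporting Oracles}

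Fix a universal word RAM with words of $O(\log n)$ bits.

\begin{definition}
Let $G$ be a connected weighted graph on $[n]$. A \emph{path-reporting oracle} of stretch $t$ for $G$ is a bit string which, run as a deterministic program on any query $(u,v)$, outputs a $u$--$v$ walk in $G$ of length at most $t\cdot d_G(u,v)$. It has no other access to $G$. It is \emph{fast} if it can return the length of this walk in polylogarithmic time, and the walk itself in polylogarithmic time per edge. The \emph{$(a,b)$-gap $\PATH_t$ problem} is to distinguish graphs with a fast oracle of at most $a$ bits from graphs with no oracle of fewer than $b$ bits.
\end{definition}

Hardness of this gap problem rules out approximation ratios below $b/a$, whether or not queries are required to be fast. Every graph has a fast oracle of stretch $2k-1$ with $O(n^{1+1/k}\log n)$ bits when its weights fit in a word~\cite{TZ05}. Storing the greedy spanner gives a slow oracle with $O(\gamma_t(n)\log n)$ bits.

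\subsection{Our Results and Techniques}

In Section~\ref{sec:sd} we prove two theorems about stored distances.

\begin{theorem}\label{thm:det}
For every $t>1$, it is NP-hard to approximate the $\SD_t$-optimization problem within a factor of $n^{1/(52t)}$.
\end{theorem}

\begin{theorem}\label{thm:tight}
Let $t>1$. Unless $\NP\subseteq\Ppoly$, no polynomial-time algorithm distinguishes instances of $\SD_t$-optimization with optimum $O(n)$ from instances with optimum $\Omega(\min\{\gamma_t(n),n^{1+1/28})\})$. In particular, for $t\ge55$ the best polynomial-time approximation ratio is then $\Theta(\gamma_t(n)/n)$.
\end{theorem}

In both theorems the small solution certifies an oracle with constant query time and linear additional space, so restricting the query time does not help. Both also hold for the sparsest $t$-spanner of a weighted graph. Theorem~\ref{thm:tight} does not assume the girth conjecture: an extremal graph is given to the reduction as advice. If the conjecture is true, then for every $k\ge28$ the random sampling of Thorup and Zwick is also an optimal approximation algorithm, up to a constant factor.

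In Section~\ref{sec:path} we turn to arbitrary programs.

\begin{theorem}\label{thm:path}
Let $\varepsilon>0$. Unless $\NP\subseteq\mathbf{BPP}$, there is no polynomial-time algorithm for
\begin{enumerate}
\item[(a)] the $(n^{3/4+\varepsilon},\Omega(n))$-gap $\PATH_t$ problem, for any $t>1$;
\item[(b)] the $(n^{1+\varepsilon},\Omega(n^{6/5}))$-gap $\PATH_9$ problem.
\end{enumerate}
Unless $\NP\subseteq\Ppoly$, there is no polynomial-time algorithm for
\begin{enumerate}
\item[(c)] the $(n,\Omega(\gamma_t(n)))$-gap $\PATH_t$ problem, for any $t\ge11$.
\end{enumerate}
\end{theorem}

All three reductions start from Exact Cover and share the framework of Section~\ref{sec:frame}. A short path for a query spells out a choice of sets, and its vertices record fingerprints of the partial sums of that choice. Different queries use different fingerprints. An exact cover works for all queries, so their paths can share resources. A wrong choice passes the fingerprint test for very few queries. Hence, if there is no exact cover, the paths begin with a common partial sum and end with scattered ones, and at some stage in between many different sums are each fairly popular. We show that such a stage is expensive. In Section~\ref{sec:sd} it requires many edges, and in Section~\ref{sec:path} it requires knowledge of many independent secrets.

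Several ingredients are known. Forcing paths to be straight by convexity is standard in distance preserver lower bounds~\cite{CE06}, and alternating between two coordinates to defeat shortcuts is due to Hesse~\cite{Hes03}. Replication, long tails and high-girth demand graphs appear in~\cite{EP07,DKR16}, and our random keys are analyzed much like the subsampling in~\cite{DKR16}. Deleting random edges of a high-girth graph is the lower bound argument of~\cite{TZ05}. Hashing was used to create gaps without PCPs by Marx~\cite{Marx13}, and Reed--Solomon codes underlie the recent polynomial hardness of the closest vector problem (see~\cite{Gao26}).

\section{The Reduction Framework}\label{sec:frame}

\subsection{Exact Cover and Popular Sums}

In the NP-complete Exact Cover problem we are given $\nu$ subsets of a universe contained in $[\nu]$, and we ask whether some of them partition the universe. We may take $\nu$ to be large by adding empty sets. Let $q>\nu$ be a prime and let $\F=\F_q$. Represent the $i$th set by $a_i=\sum X^j\in\F[X]$, where $j$ ranges over its elements, and represent the universe by $a_*$ in the same way. For $w\in\{0,1\}^\nu$ define the \emph{partial sums}
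\[s_i^w=w_1a_1+\dots+w_ia_i\qquad(0\le i\le\nu).\]
These polynomials have degree less than $\nu$, and $w$ is an exact cover if and only if $s_\nu^w=a_*$.

\begin{lemma}\label{lem:popular}
Consider a finite weighted collection of vectors $w\in\{0,1\}^\nu$ with total weight $\eta$, and let $0<\theta<\eta$. Call $s$ \emph{popular at stage $i$} if the vectors with $s_i^w=s$ have total weight more than $\theta$. If nothing is popular at stage $\nu$, then some stage has at least $\eta/(2\nu\theta)$ popular sums. If this bound exceeds $1$, that stage is not stage $0$.
\end{lemma}
\begin{proof}
At stage $0$ the only sum is $0$, and it is popular. Assign each vector to the first pair $(i,s_i^w)$ that is not popular. Each such pair receives weight at most $\theta$, and it is one of the two successors $(i,s)$, $(i,s+a_i)$ of a popular pair $(i-1,s)$. So there are at least $\eta/(2\theta)$ popular pairs, all in stages $0,\dots,\nu-1$.
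\end{proof}

\subsection{From Layered Graphs to Stretch $t$}

\begin{definition}
A \emph{core} is a graph with nonempty layers $0,\dots,L$ and edges only between consecutive layers. Layer $0$ consists of $Z$ \emph{sources} and layer $L$ of $Z$ \emph{sinks}. Each edge has a nonnegative integer \emph{penalty}. Each of the $Z^2$ source--sink pairs $\delta$, called a \emph{demand}, has an integer \emph{budget} $b(\delta)\ge0$, and every $L$-edge path joining the pair must have total penalty at least $b(\delta)$. Such a path is \emph{straight} if equality holds.
\end{definition}

Let $\Gamma$ be a bipartite graph with sides $U,U'$, with $n$ vertices and $m\ge Z^2$ edges, and with no cycle of length at most $t+1$. We call its vertices \emph{terminals}. Give each terminal in $U$ a source, and each terminal in $U'$ a sink, as its \emph{port}. Every edge of $\Gamma$ then \emph{hits} the demand formed by the ports of its ends. The next lemma is proved in Appendix~\ref{app:frame}, and we always choose the ports as it prescribes.

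\begin{lemma}\label{lem:ports}
In deterministic polynomial time we can split vertices of $\Gamma$, at most doubling their number and creating no cycle of length at most $t+1$, and choose ports so that at least $Z^2/4$ demands are hit.
\end{lemma}

Let $Q$ be a polynomially bounded integer larger than all penalties and budgets, and set
\[M=\left\lceil\max\left\{Q,\frac{Q}{t-1}\right\}\right\rceil,\qquad \Lambda=\frac{2tLM}{\lfloor t\rfloor+1-t},\qquad \ell(\delta)=LM+b(\delta).\]
Note that $\ell(\delta)<(L+1)M\le2LM\le\Lambda/t$. The \emph{wrapped graph} has four kinds of edges.
\begin{itemize}
\item Each core edge has length $M$ plus its penalty.
\item For $1\le l\le L$, a new \emph{hub} is joined to all of layers $l-1$ and $l$ by edges of length $(M+Q)/2$.
\item Each terminal is joined to its port by a \emph{tail} of length $\Lambda$.
\item An edge of $\Gamma$ that hits $\delta$ has length $(2\Lambda+\ell(\delta))/t$.
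\end{itemize}
The hub edges and tails form the \emph{skeleton}, a connected spanning subgraph with a linear number of edges. For $u\in U$ and $v\in U'$ whose ports form $\delta$, a \emph{straight route} consists of their two tails and a straight path for $\delta$. Its length is $2\Lambda+\ell(\delta)$.

\begin{lemma}\label{lem:complete}
Every straight route has stretch at most $t$. For every pair that is not an edge of $\Gamma$, the shortest path in the skeleton has stretch at most $t$.
\end{lemma}
\begin{proof}
Consider a shortest path between two vertices. If it has no edge of $\Gamma$, replace each core edge by two hub edges. Since $M+Q\le tM$, the skeleton has stretch at most $t$ for this pair. If the path has an edge of $\Gamma$ and at least one other edge, then it has a tail or a second edge of $\Gamma$, so its length is at least $3\Lambda/t$. The skeleton has diameter at most $2\Lambda+L(M+Q)\le3\Lambda$, so again its stretch is at most $t$.

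A straight route is shorter than the skeleton distance $2\Lambda+L(M+Q)$ between its ends, so these cases cover straight routes too. In the remaining case the shortest path is a single edge of $\Gamma$, and a straight route has stretch exactly $t$.
\end{proof}

\begin{lemma}\label{lem:sound}
Let the edge $uv$ of $\Gamma$ hit $\delta$. A $u$--$v$ walk of length at most $2\Lambda+\ell(\delta)$ either is a straight route, or consists of at most $t$ edges of $\Gamma$, one of which is $uv$.
\end{lemma}
\begin{proof}
A walk with no tail stays in $\Gamma$. It has at most $\lfloor t\rfloor$ edges, because $(\lfloor t\rfloor+1)\cdot2\Lambda/t=2\Lambda+4LM$. By the girth condition it contains $uv$.

Any other walk traverses tails at least twice. The remaining length is at most $\ell(\delta)<\Lambda/t$, which leaves no room for a third tail or an edge of $\Gamma$. So the rest of the walk joins the two ports through core edges and hubs. Divide it into steps, each a core edge or a pair of hub edges. A step changes the layer by at most one and has length at least $M$, and a hub step has length $M+Q$. Since $\ell(\delta)<LM+Q\le(L+1)M$, there are exactly $L$ steps and all are core edges. Their total penalty is at most $b(\delta)$, so the path is straight.
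\end{proof}

\section{$\SD_t$-Optimization Problem}\label{sec:sd}

\subsection{Fingerprints}

Assume throughout this section that $q^{2/3}\ge256\nu$. A \emph{key} is a tuple $\omega=(r_0,r_1,e_0,e_1)\in\F^4$. For a polynomial $s$, write $s[\omega]=(s(r_0),s(r_1))$. The key \emph{accepts} $w$ if $s^w_\nu[\omega]=a_*[\omega]$. For a \emph{state} $c=(c_0,c_1)\in\F^2$ and a \emph{type} $h\in\{0,1\}$, define the \emph{address}
\[\addr_h(\omega,c)=(r_h,\;c_h,\;c_{1-h}+e_h)\in\F^3.\]
Let $A(s)=\{(r,s(r),e): r,e\in\F\}$, a set of $q^2$ addresses. We use three immediate facts.
\begin{enumerate}
\item Given $\omega$ and $h$, the address determines the state.
\item For fixed $s$ and uniform $\omega$, the addresses $\addr_0(\omega,s[\omega])$ and $\addr_1(\omega,s[\omega])$ are independent and uniform in $A(s)$.
\item Distinct polynomials $s,s'$ of degree less than $\nu$ satisfy $|A(s)\cap A(s')|\le\nu q$.
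\end{enumerate}
An exact cover uses only $q^2$ addresses of each type at each stage, whatever the key. The next lemma shows that without an exact cover about $q^{7/3}$ are needed. It lets each address be paired with a random ``place'' from a set $\mathcal X$. On a first reading one may take $|\mathcal X|=1$, in which case~\eqref{eq:mix} holds trivially.

\begin{lemma}\label{lem:finger}
Suppose there is no exact cover. Let $\omega$ be a uniform key, and for $1\le i\le\nu$ and $h\in\{0,1\}$ let $\xi_{i,h}$ be a random element of a finite set $\mathcal X$. Assume that for every $i$, every value of $\omega$, and all $T_0,T_1\subseteq\mathcal X$ of densities $\mu_0,\mu_1$,
\begin{equation}\label{eq:mix}
\Pr[\xi_{i,0}\in T_0,\ \xi_{i,1}\in T_1\mid\omega]\le\mu_0\mu_1+q^{-1/3}\sqrt{\mu_0\mu_1}.
\end{equation}
Let $K_{i,h}\subseteq\mathcal X\times\F^3$ be fixed sets. Suppose that with probability at least $1/64$, the key accepts some $w$ such that $(\xi_{i,h},\addr_h(\omega,s_i^w[\omega]))\in K_{i,h}$ for all $i$ and $h$. Then
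\[\sum_{i,h}|K_{i,h}|\ge\frac{|\mathcal X|\,q^{7/3}}{512\nu}.\]
\end{lemma}
\begin{proof}
Choose one such $w$ for each successful outcome, weighted by the probability of the outcome, and let $\theta=q^{-2/3}$. Any final sum $s$ differs from $a_*$, so $s[\omega]=a_*[\omega]$ with probability at most $(\nu/q)^2\le\theta$. Thus nothing is popular at stage $\nu$. By Lemma~\ref{lem:popular}, some stage $i\ge1$ has at least
\[N=\left\lfloor\frac{q^{2/3}}{128\nu}\right\rfloor\ge\frac{q^{2/3}}{256\nu}\]
popular sums.

Fix a popular sum $s$ at this stage, and let $\rho_h$ be the fraction of $\mathcal X\times A(s)$ that lies in $K_{i,h}$. Let $\mu_h(\omega)$ be the density of $\{x:(x,\addr_h(\omega,s[\omega]))\in K_{i,h}\}$. By the second fact, $\mu_0$ and $\mu_1$ are independent with means $\rho_0$ and $\rho_1$. Popularity, \eqref{eq:mix} and Jensen's inequality give
\[\theta<\mathbb E\left[\mu_0\mu_1+\sqrt{\theta\mu_0\mu_1}\right]\le\rho_0\rho_1+\sqrt{\theta\rho_0\rho_1}.\]
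Hence $\sqrt{\rho_0\rho_1}\ge\sqrt\theta/2$, and so $\rho_0+\rho_1\ge\sqrt\theta=q^{-1/3}$. Now sum over $N$ popular sums and subtract the pairwise overlaps, which are bounded by the third fact:
\[\frac{|K_{i,0}|+|K_{i,1}|}{|\mathcal X|q^2}\ge Nq^{-1/3}-2\binom N2\frac{\nu}{q}\ge\frac{Nq^{-1/3}}2\ge\frac{q^{1/3}}{512\nu}.\qedhere\]
\end{proof}

\subsection{Reduction}

The construction has positive integer parameters $p,B,D,R$. Let $J=2\nu D+1$. \emph{Column} $j\in\{1,\dots,J-1\}$ has stage $i(j)=\lceil j/(2D)\rceil$ and type $h(j)=j\bmod2$, so there are $D$ columns of each stage and type.

A \emph{line} is a pair $\lambda=(\alpha,\beta)$ with $\alpha,\beta\in[B]^p$. There are $P=B^{2p}$ lines, and each has a key, to be chosen in Section~\ref{sec:keys}. The \emph{positions} of the line are
\[x_j(\lambda)=(J-j)\alpha+j\beta\in[JB]^p\qquad(0\le j\le J).\]
A \emph{gate} is a triple consisting of a column, a position and an address. For a line $\lambda$ with key $\omega$, let $g_j(\lambda,c)=(j,x_j(\lambda),\addr_{h(j)}(\omega,c))$. A set $K$ of gates \emph{serves} $\lambda$ if $\omega$ accepts some $w$ with
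\begin{equation}\label{eq:serve}
g_j(\lambda,s^w_{i(j)}[\omega])\in K\quad\text{for every column }j.
\end{equation}
If $w$ is an exact cover, then all lines are served by the set $K^w$ that contains, in each column $j$, all gates with address in $A(s^w_{i(j)})$. This set has at most $J^{p+1}B^pq^2$ gates.

Create two nodes $g^-,g^+$ for each gate $g$, a start node at position $J\alpha$ for each $\alpha$, and an end node at position $J\beta$ for each $\beta$. A line $\lambda=(\alpha,\beta)$ with key $\omega$ contributes the following \emph{links}:
\begin{itemize}
\item from start node $\alpha$ to $g_1(\lambda,c)^-$, for $c\in\{0,a_1[\omega]\}$;
\item from $g_{j-1}(\lambda,c)^+$ to $g_j(\lambda,c)^-$, for $2\le j\le J-1$ and every state $c$, and also to $g_j(\lambda,c+a_i[\omega])^-$ if $j$ is the first column of stage $i$;
\item from $g_{J-1}(\lambda,a_*[\omega])^+$ to end node $\beta$.
\end{itemize}
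The number of nodes and links is $O(S)$, where $S=J^{p+1}B^pq^3+JPq^2$.

To make gates cost more than links we add a coordinate, the \emph{height}. The core has a copy of each node $g^\pm$ at each height in $[JR]$. Its sources and sinks are copies of the start and end nodes at the heights $(J-1)y$, $y\in[R]$. Each link is copied at every height at which both its ends exist. A \emph{replica} is a pair $(y,y')\in[R]^2$, and its heights are $z_j=(J-1-j)y+jy'$ for $0\le j\le J-1$. For each replica and each gate $g$ in column $j$, a \emph{gate edge} joins $g^-$ at height $z_{j-1}$ to $g^+$ at height $z_j$.

Links and gate edges alternate, so $L=2J-1$. A demand is a line together with a replica, so $Z^2=PR^2$. The penalty of an edge is the squared Euclidean length of its change in position and height. The budget of a demand is $J\|\beta-\alpha\|^2+(J-1)(y'-y)^2$.

\subsection{Analysis}

An $L$-edge path for a demand changes the position by $J(\beta-\alpha)$ over $J$ links, and the height by $(J-1)(y'-y)$ over $J-1$ gate edges. By strict convexity its penalty is at least the budget, with equality exactly when both coordinates change at a constant rate. So we have a core, and the vertex of a straight path in layer $l$ has position $x_{\lceil l/2\rceil}(\lambda)$ and height $z_{\lfloor l/2\rfloor}$.

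Two positions with known distinct indices determine the line, and two heights with known distinct indices determine the replica. This has three consequences.
\begin{enumerate}
\item[(i)] Different replicas have different gate edges.
\item[(ii)] Two vertices that are at least two layers apart lie on a common straight path for at most one demand.
\item[(iii)] A demand with line $\lambda$ has a straight path using only gates of $K$ if and only if $K$ serves $\lambda$.
\end{enumerate}
For (iii), note that a straight path uses only links of $\lambda$. Since the address determines the state, the path leaves each gate in the state in which it entered. Its choices at the start of each stage therefore define an accepted vector $w$ satisfying~\eqref{eq:serve}. The converse is immediate.

Wrap this core using a graph $\Gamma$ with $n$ vertices and at least $PR^2$ edges. Let $G$ be the result and $(V,d)$ its shortest-path metric, so that $|V|=O(n+JRS)$.

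\begin{lemma}\label{lem:sdyes}
If there is an exact cover, then $G$ has a $t$-spanner with $O(n+JRS+R^2J^{p+1}B^pq^2)$ edges. These edges certify an oracle of stretch $t$ for $(V,d)$ with $O(|V|)$ words and constant query time.
\end{lemma}
\begin{proof}
Take the skeleton, all copies of links, and all gate edges of the gates in $K^w$. By (iii), every pair in $U\times U'$ has a straight route in this subgraph. Answer those queries with the length of a straight route, and all others with the skeleton distance. The stretch is at most $t$ by Lemma~\ref{lem:complete}. Each answer is computed in constant time from the layers of the two points or, for terminals, the coordinates of their ports.
\end{proof}

\begin{lemma}\label{lem:sdno}
Let $0<\kappa\le P$, and suppose that no set of at most $\kappa$ gates serves more than $P/16$ lines. Then every $t$-spanner $H$ of $(V,d)$, and hence every $t$-spanner of $G$, has size at least $\kappa R^2/(6(t+2))$.
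\end{lemma}
\begin{proof}
Fix a shortest path in $G$ for each pair in $H$. For each edge $uv$ of $\Gamma$, take a shortest $u$--$v$ path in $H$ and expand it into a walk in $G$. Lemma~\ref{lem:sound} applies to this walk. If it is not a straight route, then $uv$ lies on one of the fixed paths that has at most $t$ edges. This accounts for at most $t|H|$ edges of $\Gamma$, and so for at most $t|H|$ demands.

Now suppose that the walk is a straight route. Project each pair of $H$ by replacing terminals with their ports. If some pair used by the walk projects to vertices at least two layers apart, charge the demand to that pair. By (ii), at most $|H|$ demands are charged. Otherwise every gate edge on the route is the projection of a pair of $H$.

Let $K_{y,y'}$ be the set of gates whose edge in replica $(y,y')$ is such a projection. By (iii), in the last case this set serves the line of the demand. By (i), $\sum|K_{y,y'}|\le|H|$, so at most $|H|/\kappa$ replicas have $|K_{y,y'}|>\kappa$. Each of these contributes at most $P$ demands, and every other replica at most $P/16$. At least $PR^2/4$ demands are hit, so
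\[\frac{PR^2}4\le(t+1)|H|+\frac{P|H|}{\kappa}+\frac{PR^2}{16}.\]
The lemma follows because $P/\kappa\ge1$.
\end{proof}

\subsection{Choosing the Keys}\label{sec:keys}

We first give an explicit choice.

\begin{lemma}\label{lem:explicit}
Let $p=5$, $B=q$ and $D=1$. Define the key $\omega\in\F^4$ of the line $(\alpha,\beta)$ by
\[\beta-\alpha\equiv(\zeta,\zeta^2,\zeta^3,\zeta^4,\zeta^5)+(0,\omega)\pmod q.\]
If there is no exact cover, then no set of at most $q^{22/3}/(600\nu)$ gates serves more than $P/16$ lines.
\end{lemma}
\begin{proof}
Choose a uniform line. Let $\mathcal X=\F^5$, and let $\xi_{i,h}$ be the position of the line, modulo $q$, in the column of stage $i$ and type $h$. We have $x_j=J\alpha+j(\beta-\alpha)$ and $0<J<q$. So for each $j$, the variables $x_j\bmod q$, $\zeta$ and $\omega$ are independent and uniform. Given $\omega$, the two places of a stage are therefore a uniform point and its translate by an independent random point of a shifted moment curve.

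Weil's bound~\cite{Weil48} says that for a prime $q>5$ and a nonconstant $\varphi\in\F[X]$ of degree at most $5$, the mean of $\exp(2\pi\sqrt{-1}\,\varphi(\zeta)/q)$ over $\zeta\in\F$ has modulus at most $4/\sqrt q$. Thus every nontrivial character of $\F^5$ has mean of modulus at most $4/\sqrt q\le q^{-1/3}$ on the translation, using $q\ge4096$. Expand the indicators of $T_0$ and $T_1$ in characters. The trivial character contributes $\mu_0\mu_1$, and by Cauchy--Schwarz and Parseval the others contribute at most $q^{-1/3}\sqrt{\mu_0\mu_1}$. This is~\eqref{eq:mix}. Reducing the positions of a gate set modulo $q$ does not increase its size, so Lemma~\ref{lem:finger} completes the proof.
\end{proof}

Compared with $|K^w|\le J^6q^7$, this is a gap of $q^{1/3}/\mathrm{poly}(\nu)$, and we may take $q$ to be a large power of $\nu$. For the tight bound we need $\kappa$ to be as large as the number of lines. Random keys achieve this.

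\begin{lemma}\label{lem:random}
Let $p=1$, $B\ge32$ and $q^{7/3}>2^{15}\nu B$, and suppose that the number of gates is at most $e^{D/1024}-1$. Give the lines independent uniform keys. If there is no exact cover, then with probability at least $1/2$ no set of at most $P=B^2$ gates serves more than $P/16$ lines.
\end{lemma}
\begin{proof}
Call a gate set \emph{thin} if it has at most $P/D$ gates and occupies exactly one column of each stage and type. It \emph{weakly serves} a line if the key accepts some $w$ satisfying~\eqref{eq:serve} in those columns. Suppose that $|K|\le P$ and $K$ serves at least one line. Keeping its least populated column of each stage and type gives a thin set that weakly serves every line served by $K$. So it is enough to consider thin sets.

Fix a thin set. Each of its gates lies at the position of at most $B$ lines, since $x_j$ and $\alpha$ determine $\beta$. On average a line therefore has at most $B$ of these gates at its positions, and at most $P/64$ lines have more than $64B$. Since $64B<q^{7/3}/(512\nu)$, Lemma~\ref{lem:finger} with $|\mathcal X|=1$ shows that each other line is weakly served with probability less than $1/64$.

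The expected number of weakly served lines is thus at most $P/32$, and these events are independent. By Hoeffding's inequality the number exceeds $P/16$ with probability at most $e^{-P/512}$. There are at most $(e^{D/1024})^{P/D}=e^{P/1024}$ thin sets, so the failure probability is at most $e^{-P/1024}<1/2$.
\end{proof}

Theorems~\ref{thm:det} and~\ref{thm:tight} now follow from Lemmas~\ref{lem:sdyes} and~\ref{lem:sdno} by setting the parameters, which we do in Appendix~\ref{app:sd}.

\section{Path-Reporting Oracles}\label{sec:path}

A short program can describe a large set of edges, so counting edges is no longer enough. We instead make a path reveal a secret bit at each step. The secrets come from random bivariate polynomials. They are compressible along the graph of one partial sum, but not across the graphs of many.

We use the following theorem of Kedlaya and Umans~\cite{KU11}. For every fixed $\varepsilon>0$, a polynomial of sufficiently large degree $a$ over $\F_q$ can be stored in $a^{1+\varepsilon}\log^{1+o(1)}q$ bits so that it can be evaluated at any point in time $\mathrm{polylog}(a)\log^{1+o(1)}q$.

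\subsection{Reduction}

Fix a rational $0<\varepsilon<1/10$. Let $\Gamma$ be bipartite with no cycle of length at most $t+1$, with $n\ge\nu^{10/\varepsilon}$ vertices and $m$ edges, where $n/3\le m\le n^{3/2}$. Set
\[N=\left\lceil n^{-\varepsilon}(n^2/m)^{1/4}\right\rceil,\qquad 64N^2\nu^2\le q\le128N^2\nu^2,\qquad Z=q\left\lfloor\sqrt m/q\right\rfloor,\qquad L=\nu^2+1,\]
with $q$ prime. Then $N\ge2$ and $q=O(\nu^2n^{1-2\varepsilon}/\sqrt m)=o(\sqrt m)$, so $m/4\le Z^2\le m$.

A demand $\delta=(\alpha,\beta)\in[Z]^2$ has positions $x_l=(L-l)\alpha+l\beta$, \emph{key} $r=\beta\bmod q$, and \emph{group} $(\alpha,\lfloor\beta/q\rfloor)$. There are $Z^2/q$ groups, each containing one demand for each key.

Layer $l\in\{1,\dots,\nu^2\}$ has stage $i(l)=\lceil l/\nu\rceil$. Its vertices are the triples $(x,c,\chi)$ consisting of a position $x\in[LZ]$, a state $c\in\F$ and a bit $\chi$. Source $\alpha$ has position $L\alpha$ and state $0$, and sink $\beta$ has position $L\beta$. For $1\le l\le\nu^2$, the demand $\delta$ contributes all edges from position $x_{l-1}$ and state $c$ in layer $l-1$ to position $x_l$ and state $c'$ in layer $l$, with arbitrary bits. Here either $c'=c$, or $l$ is the first layer of stage $i$ and $c'=c+a_i(r)$. It also joins the two vertices with position $x_{L-1}$ and state $a_*(r)$ in layer $L-1$ to sink $\beta$.

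The penalty of an edge is its squared change in position, and $b(\delta)=L(\beta-\alpha)^2$. As before this is a core, each edge belongs to exactly one demand, and a straight path for $\delta$ uses only edges of $\delta$. Such a path has states $s^w_{i(l)}(r)$ for some $w$ with $s^w_\nu(r)=a_*(r)$. The core has $O(L^2Zq)=O(\nu^6n^{1-2\varepsilon})$ vertices, so its wrapped graph $G^+$ has $\Theta(n)$ vertices.

The output $G$ is a random subgraph of $G^+$. For each group $g$ and each $1\le l\le\nu^2$, independently choose a uniform polynomial $f_{g,l}\in\F[X,Y]$ of total degree less than $2N\nu$. Then delete edges as follows.
\begin{itemize}
\item An edge of a demand with group $g$ and key $r$ that enters $(x,c,\chi)$ in layer $l$ is kept only if $\chi$ is the parity of $f_{g,l}(r,c)$, read as an integer in $[q]$.
\item Each edge of $\Gamma$ is kept independently with probability $1/2$.
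\end{itemize}
We number the core vertices lexicographically and the terminals in order of their ports.

\subsection{Analysis}

\begin{lemma}\label{lem:pathyes}
If there is an exact cover, then $G$ always has a fast oracle with $O(m^{5/4}n^{-1/2+3\varepsilon})$ bits.
\end{lemma}
\begin{proof}
Store the Exact Cover instance, an exact cover $w$, and the $2Z$ boundaries between the terminals of different ports. For each $g$ and $l$, store the univariate polynomial $f_{g,l}(X,s^w_{i(l)}(X))$ using~\cite{KU11}. Its degree is less than $2N\nu^2$. The total number of coefficients is
\[\frac{Z^2}{q}\cdot\nu^2\cdot2N\nu^2=O\left(\frac{m\nu^2}{N}\right)=O\left(\nu^2m^{5/4}n^{-1/2+\varepsilon}\right),\]
which gives the size bound.

For a query in $U\times U'$, find the ports by binary search and report the straight route defined by $w$. Its states take $O(\nu^2)=O(L)$ field operations in total, and each of its bits takes one evaluation of a stored polynomial. For other queries report a shortest path in the skeleton, which needs only the ports and arithmetic on vertex numbers. In both cases the length is given by a formula. These paths lie in $G$, and deleting edges does not decrease distances, so Lemma~\ref{lem:complete} bounds the stretch.
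\end{proof}

\begin{lemma}\label{lem:rank}
Suppose there is no exact cover. For each $r$ in a set of at least $q/16$ keys, let $w(r)$ satisfy $s^{w(r)}_\nu(r)=a_*(r)$. Then for some stage $i\ge1$ there are $N^2\nu$ points of the form $(r,s_i^{w(r)}(r))$ at which a uniform polynomial of total degree less than $2N\nu$ takes independent uniform values.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:popular} with unit weights and $\theta=2N\nu$. A final sum agrees with $a_*$ at fewer than $\nu$ keys, so none is popular. We obtain a stage $i\ge1$ with at least $q/(64N\nu^2)\ge N$ popular sums. Let $\sigma_1,\dots,\sigma_N$ be distinct ones.

For each $j$, more than $2N\nu$ keys have $s_i^{w(r)}=\sigma_j$. At fewer than $N\nu$ of them does $\sigma_j$ agree with an earlier $\sigma_h$. Choose $N\nu$ of the others, and let $C_j$ be the corresponding set of points $(r,\sigma_j(r))$. The polynomials
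\[\varphi(X)\prod_{h<j}\bigl(Y-\sigma_h(X)\bigr),\qquad\deg\varphi<N\nu,\]
have total degree less than $2N\nu$ and vanish on $C_1,\dots,C_{j-1}$. By interpolation they take any prescribed values on $C_j$. Treating $j=1,\dots,N$ in order, we see that evaluation on $C_1\cup\dots\cup C_N$ is a surjective linear map. It therefore sends the uniform distribution to the uniform distribution.
\end{proof}

\begin{lemma}\label{lem:pathno}
If there is no exact cover, then with probability $1-o(1)$ every path-reporting oracle of stretch $t$ for $G$ has more than $Z^2/5000$ bits.
\end{lemma}
\begin{proof}
Fix a program that halts on all queries. Its answers do not depend on the random choices, and we bound the probability that they are all correct for $G$. Call an edge $uv$ of $\Gamma$ \emph{routed} if the answer to $(u,v)$ is a straight route of $G^+$.

Suppose that $uv$ is not routed. If the answer contains the edge $uv$, it is correct only if that edge was kept. If it does not, then by Lemma~\ref{lem:sound} it is correct only if that edge was deleted. So if at least $Z^2/8$ edges are not routed, the program is correct with probability at most $2^{-Z^2/8}$.

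Otherwise, by Lemma~\ref{lem:ports}, the answers contain straight paths for at least $Z^2/8$ demands. Fix one path for each. At least $Z^2/(16q)$ groups contain at least $q/16$ of these demands. In each such group $g$, apply Lemma~\ref{lem:rank} to obtain a stage $i$. In each of the $\nu$ layers $l$ of that stage, the paths specify the parities of $N^2\nu$ independent uniform values of $f_{g,l}$. This gives $N^2\nu^2\ge q/128$ independent values per group, and at least $Z^2/2048$ in total. Each parity is right with probability at most $2/3$, and all must be right for the paths to lie in $G$.

In both cases the program is correct with probability at most $2^{-Z^2/4096}$. A union bound over all strings of at most $Z^2/5000$ bits proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Lemmas~\ref{lem:pathyes} and~\ref{lem:pathno} give a gap between $O(m^{5/4}n^{-1/2+3\varepsilon})$ and $\Omega(m)$, where $\varepsilon$ is as small as we like and $n$ is polynomial in $\nu$. For (a), let $\Gamma$ be a path. For (b), let $\Gamma$ be the incidence graph of a generalized hexagon~\cite{Ben66}, which is explicit and has girth $12$ and $m=\Theta(n^{6/5})$.

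For (c), give the reduction as advice a bipartite subgraph, with at least half the edges, of an extremal graph for $\gamma_t(n)$. Since $t\ge11$ we have $m=O(n^{7/6})$, so the small oracle has $O(n^{23/24+3\varepsilon})=o(n)$ bits. Passing to a random set of $n$ vertices shows that $\gamma_t(O(n))=O(\gamma_t(n))$, so the lower bound also holds in terms of the number of vertices of $G$. Finally, a randomized polynomial-time algorithm with polynomial advice for Exact Cover implies $\NP\subseteq\Ppoly$.
\end{proof}

\section{Conclusion and Future Work}

The logarithmic approximations of~\cite{DZ17} depend on fixing the shape of the oracle. Against all oracles that store distances, or all programs that report paths, a polynomial loss is unavoidable. For large stretch, efficient preprocessing cannot even recognize that an input is much easier than the worst case.

Several questions remain. Theorem~\ref{thm:tight} is tight only for $t\ge55$, and we have not determined the right ratio for small stretch. Our instances are weighted and use the stretch bound exactly, so they say nothing about unweighted spanners or about algorithms that may exceed the stretch slightly. Finally, Theorem~\ref{thm:path} needs the oracle to report paths. NP-hardness for arbitrary programs that return only a distance estimate appears to be closely related to polynomial-factor hardness of minimizing programs for partial truth tables.

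\appendix

\section{Proofs in Section~\ref{sec:frame}}\label{app:frame}

\begin{proof}[Proof of Lemma~\ref{lem:ports}]
Split each vertex of large degree into as few vertices as possible of degree at most $\lceil\sqrt m\rceil$, dividing its edges among them. This adds at most $2\sqrt m\le n$ vertices. A cycle in the new graph gives a closed trail of the same length in the old one, so no short cycle appears.

Now choose all ports independently and uniformly. Two adjacent edges hit the same demand with probability $1/Z$, and two disjoint edges with probability $1/Z^2$. Each edge is adjacent to at most $2\sqrt m$ others. Since $Z\le\sqrt m$, the expected number of ordered pairs of edges, equal or not, that hit the same demand is at most
\[m+\frac{2m^{3/2}}{Z}+\frac{m^2}{Z^2}\le\frac{4m^2}{Z^2}.\]
The method of conditional expectations finds ports that meet this bound. By Cauchy--Schwarz, at least $Z^2/4$ demands are then hit.
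\end{proof}

\section{Proofs in Section~\ref{sec:sd}}\label{app:sd}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Take a prime $q$ between $\nu^{2000}$ and $2\nu^{2000}$, and use the keys of Lemma~\ref{lem:explicit}. Thus $J=2\nu+1$ and $P=q^{10}$. Let $\tau=\lfloor t\rfloor$, $R=q^{5\tau}$ and $n_0=q^7R^2\le q^{17t}$.

We need a graph $\Gamma$ with at least $PR^2=q^3n_0$ edges. Start with $2n_0$ isolated vertices on each side. As long as possible, join two vertices on opposite sides that have degree less than $q^3$ and are at distance more than $\tau$. No cycle of length at most $\tau+1$ is created. Suppose that at the end some left vertex has degree less than $q^3$. Then all right vertices of degree less than $q^3$ are within distance $\tau$ of it, so there are at most $2q^{3\tau}\le n_0$ of them. In either case one side has at least $n_0$ vertices of degree $q^3$, as required.

Since $R\ge q^5$, we have $JRS=O(J^7q^{12}R)=O(\nu^7n_0)$. So the metric has $n=O(\nu^7n_0)$ points. If there is an exact cover, the optimum is $O(\nu^7n_0)$ by Lemma~\ref{lem:sdyes}. Otherwise Lemma~\ref{lem:sdno} with $\kappa=q^{22/3}/(600\nu)$ shows that it is $\Omega(n_0q^{1/3}/\nu)$. The gap is $\Omega(q^{1/3}/\nu^8)$, while $n^{1/(52t)}=O(\nu q^{17/52})$. The gap is the larger of the two for large $\nu$, because $q^{1/3-17/52}=q^{1/156}\ge\nu^{12}$.
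\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $n=\nu^{3000}$. The advice is a bipartite graph $\Gamma$ on $n$ vertices with no cycle of length at most $t+1$ and with
\[m=\min\left\{\lceil\gamma_t(n)/2\rceil,\lfloor n^{29/28}\rfloor\right\}\ge n/3\]
edges. Let $\Delta=\lceil m/n\rceil\le3m/n$, $p=1$, $D=\lceil1024\ln n\rceil$ and $J=2\nu D+1$. Let $q$ be the least prime greater than $(2^{15}\nu\Delta J^2)^3$, and set
\[B=\Delta J^2q^2,\qquad R=\lfloor\sqrt m/B\rfloor.\]
Then $q^{2/3}\ge256\nu$ and $q^{7/3}>2^{15}\nu B$. Also $B=O(\Delta^7\nu^{20}\log^{14}n)$, so
\[B^4=O\left(\Delta\cdot n^{27/28}\cdot n^{80/3000}\log^{56}n\right)=o(\Delta n)=o(m).\]
It follows that $R\ge B$ and $m/4\le PR^2\le m$. The number of gates is at most $J^2Bq^3\le B^2q\le B^3=o(n)$. So Lemma~\ref{lem:random} applies, and we choose the keys at random.

We have $S=O(JB^2q^2)$, and hence
\[JRS=O\left(\frac{B^3R}{\Delta}\right)=O\left(\frac{B^2R^2}{\Delta}\right)=O(n),\qquad R^2J^2Bq^2=\frac{B^2R^2}{\Delta}\le n.\]
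Thus the metric has $\Theta(n)$ points. If there is an exact cover, its optimum is $O(n)$ by Lemma~\ref{lem:sdyes}. If there is none, then with probability at least $1/2$, Lemma~\ref{lem:sdno} applies with $\kappa=P$ and the optimum is $\Omega(PR^2)=\Omega(m)$. Since $\gamma_t(O(n))=O(\gamma_t(n))$, this is the claimed gap. An algorithm distinguishing the two cases would decide Exact Cover in randomized polynomial time with polynomial advice, and so $\NP\subseteq\Ppoly$.

For $t\ge55$ we have $\gamma_t(n)=O(n^{1+1/28})$. The gap is then $\Omega(\gamma_t(n)/n)$, which matches the ratio of the greedy algorithm.
\end{proof}

\end{document}
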